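# An a priori error estimate through shocks for an invariant-domain preserving approximation of the compressible Euler equations with general equations of state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an algebraic rate of convergence for an explicit, conservative approximation of the full one-dimensional Euler system that preserves the minimum principle on the specific entropy. The CFL number is fixed and the equation of state is general. The initial datum has small total variation, so the solution may contain infinitely many interacting shocks and contacts. The method is the Lax–Friedrichs scheme (or Godunov's scheme, for supersonic flow), followed by a conservative repair of cells that leave a fixed ball. We show that the repair is idle in all but a vanishing fraction of the time steps. No bound on the numerical solution and no arithmetic condition on the shock speeds is assumed.

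## 1. Introduction

Shock-capturing methods for real materials are designed to keep the computed state physically admissible. A basic constraint is the minimum principle on the specific entropy [Ta]. The invariant-domain preserving methods of Guermond and Popov [GP] enforce it when the wave speeds in the Riemann problem can be bounded. Clayton and Tovar [CT] found a suitable wave speed for equations of state with fundamental derivative $G>1$; see also [FM]. They point out that such a method might still converge to the wrong solution. What one ultimately wants is a bound on the error in the presence of shocks.

For scalar equations such a bound is due to Kuznetsov [Ku]. For systems with data of small total variation, the entropy solution is unique and stable [Br]. Rates are known for Glimm's scheme [BM] and for vanishing viscosity in the genuinely nonlinear case [BY], and the semidiscrete upwind scheme converges [Bi]. These results rest on total variation bounds, which fail in general for fully discrete schemes: a shock whose speed resonates with the grid emits long oscillatory tails [Se, BBJ].

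Results for fully discrete schemes have therefore concerned special situations. They cover Temple systems [LT], isentropic flow without a rate [DCL], Lipschitz solutions [CMS, LSY], and discrete shocks with rational or Diophantine speed [MR, LX, LY]. Other estimates are conditional on properties of the computed solution [BCS, Le].

The main contribution of this paper is the estimate
$$\max_{t^n\le t_f}\|u_h^n-u(t^n)\|_{L^1(\mathbb R)}\le C\,h^{1/60}$$
for the $3\times3$ Euler system at fixed CFL number. It holds for every compactly supported perturbation of a constant state with small total variation (Theorem 6.3). To our knowledge, no a priori rate was known in this setting for a conservative shock-capturing scheme.

The exponent is not optimized. The scheme uses a constant wave speed bound, and it includes a repair step in the spirit of [SW]. We prove that the repair acts in at most a fraction $O(h^{1/20})$ of the time steps, but not that it never acts. The estimate applies to the unrepaired scheme as long as its values stay in the ball.

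The proof uses the relative entropy of Dafermos and DiPerna [Da, Di], with the weights and shifts of Kang and Vasseur [KV]. Comparison with a shifted front tracking function comes from Chen, Krupa and Vasseur [CKrV]. It was applied to an inviscid limit in [CKaV] and made quantitative for weak solutions in [CFK]. The temperature weight at a contact is due to Serre and Vasseur [SV]; see also [FLV].

The new ingredient is a relative entropy inequality for a discrete shock of any speed. We build the resonant tail of a shifted shock and include it in the comparison function on triangles chosen by a stopping rule. A bilinear estimate controls its effect. We also use a front tracking construction with polynomially many interactions.

Sections 2 and 3 recall the model and the Riemann problem, and Section 4 defines the scheme. Section 5 treats single waves, and Section 6 combines them. Three technical lemmas are proved in the appendices.

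## 2. The model

### 2.1. The compressible Euler equations

We consider
$$\partial_tu+\partial_xf(u)=0,\qquad u=(\rho,\rho v,E),\qquad f(u)=\mu\big(\rho v,\ \rho v^2+p,\ v(E+p)\big),\tag{2.1}$$
with $E=\rho e+\frac12\rho v^2$. The constant $\mu>0$ is the mesh ratio, which we have absorbed by rescaling time. Thus $\Delta t=h$ throughout. The eigenvalues of $f'$ are $\lambda_1<\lambda_2=\mu v<\lambda_3$. A superscript $\rho$ denotes the mass component, so $f^\rho=\rho\lambda_2$.

### 2.2. The equation of state and thermodynamics

The equation of state is $e=e(\tau,s)$, with $\tau=1/\rho$. The pressure is $p=-\partial_\tau e$, the temperature is $\theta=\partial_se$, and the fundamental derivative is $G=-\tau\partial_\tau^2p/(2\partial_\tau p)$. Fix a reference state $u_*$.

**Assumption 2.1 (Thermodynamic assumptions).** Near $u_*$ the function $e$ is smooth and has positive definite Hessian, $\theta>0$, and $G\ne0$.

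This holds for ideal and stiffened gases. It also holds for the equations of state of [CT] wherever they are smooth and have positive definite Hessian. The pressure may be negative.

The entropy $\eta=-\rho s$ then has positive definite Hessian, and its flux is $q=\lambda_2\eta$. Fields 1 and 3 are genuinely nonlinear [GR]. Choose eigenvectors $r_i$ orthonormal for $\eta''$, with $\nabla\lambda_i\cdot r_i>0$ for $i=1,3$. Put $\ell_i=\eta''r_i$ and $\gamma=\nabla\lambda_1\cdot r_1$.

**Remark 2.2 (Constants).** We choose a large number $K$, then a small radius $r$, and then a bound $\varepsilon\ll r^3$ for the total variation. In Sections 2–5 and the appendices, the constants in $c$, $C$, $O(\cdot)$ and $\lesssim$ depend only on the equation, on $u_*$, on the coefficients of the scheme and on $K$.

### 2.3. Relative entropy

Set
$$\begin{aligned}\eta(u|U)&=\eta(u)-\eta(U)-\eta'(U)\cdot(u-U),\\ q(u;U)&=q(u)-q(U)-\eta'(U)\cdot(f(u)-f(U)),\\ f(u|U)&=f(u)-f(U)-f'(U)(u-U).\end{aligned}$$
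Then
$$\partial_U\eta(u|U)=-\eta''(U)(u-U),\qquad \partial_Uq(u;U)=-\eta''(U)(f(u)-f(U)).\tag{2.2}$$

Let $u,U=u_*+O(r)$ and $\lambda=\lambda_1(u_*)+O(r)$. Write $z=u-U$, $z_i=\ell_i\cdot z$ and $z_\perp=(z_2,z_3)$, using the eigenvectors at any state $u_*+O(r)$. Taylor expansion gives, with constants independent of $K$,
$$q(u;U)-\lambda\eta(u|U)\ge c|z_\perp|^2-Cr|z|^2,\qquad \ell_1\cdot f(u|U)=\tfrac\gamma2z_1^2+O(|z_\perp||z|+r|z|^2).\tag{2.3}$$

## 3. The Riemann problem

The facts in this section are classical [Br]. For $i=1,3$, let $\Psi_i(\sigma)u=u+\sigma r_i(u)+O(\sigma^2)$ be the Lax wave curve. It is the flow of $r_i$ for $\sigma\ge0$ (expansions) and the shock curve for $\sigma<0$. Let $\Psi_2(\sigma)$ add $\sigma$ to $s$ at fixed $v$ and $p$. These maps are $C^2$, so $\Psi_i(\sigma)$ has Lipschitz constant $1+O(|\sigma|)$ and
$$\Psi_i(\sigma)\Psi_l(\sigma')-\Psi_l(\sigma')\Psi_i(\sigma)=O(|\sigma\sigma'|),\qquad \Psi_i(\sigma')\Psi_i(\sigma)-\Psi_i(\sigma+\sigma')=O(|\sigma\sigma'|).\tag{3.1}$$
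A small jump is resolved into three waves whose total strength is comparable to the jump. The *exact speed* of a shock or contact is its Rankine–Hugoniot speed. For an expansion we use $\lambda_1$ of the left state or $\lambda_3$ of the right state.

The entropy solutions form an $L^1$-Lipschitz semigroup $\mathsf S_t$. Its domain contains all functions in $u_*+L^1$ of sufficiently small total variation. We use the following form of the error formula [Br, Theorem 2.9 and Lemma 9.1].

**Lemma 3.1 (Error formula).** Let $w(t)$ take values in this domain and be piecewise constant in $x$. Suppose it has finitely many polygonal jump lines $X(t)$ of bounded speed, and finitely many discontinuities in time. Then
$$\|w(t_1)-\mathsf S_{t_1}w(0)\|_{L^1}\lesssim\sum_{t\le t_1}\|w(t+)-w(t-)\|_{L^1}+\int_0^{t_1}\sum_{\rm jumps}\mathrm{err}\;dt.$$
For a jump $(w_-,w_+)$ and any small wave $(i,\sigma)$ issuing from $w_-$ with exact speed $\kappa$, one may take
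$$\mathrm{err}=|w_+-\Psi_i(\sigma)w_-|+|\sigma||\dot X-\kappa|+\sigma^2\mathbf 1_{\rm expansion}.$$

## 4. Approximation technique

Let $\mathcal K=\{|u-u_*|\le r\}$. The grid values $u^n_j$ lie in $\mathcal K$ and equal $u_*$ for large $|j|$. We write $u_h^n$ for the corresponding piecewise constant function. A time step has two stages.

*Predictor.* Fix $\hat\lambda$ with $\max_i|\lambda_i(u_*)|<\hat\lambda<1$. The Lax–Friedrichs predictor is
$$\hat u^n_j=(1-\hat\lambda)u^n_j+\hat\lambda\,\overline u(u^n_{j-1},u^n_{j+1}),\qquad \overline u(u_L,u_R)=\frac{u_L+u_R}2-\frac{f(u_R)-f(u_L)}{2\hat\lambda}.\tag{4.1}$$
If $0<\lambda_1(u_*)<\lambda_3(u_*)<1$, one may instead use Godunov's scheme,
$$\hat u^n_j=u^n_j-f(u^n_j)+f(u^n_{j-1}).\tag{4.2}$$

*Repair.* While some cell lies outside $\mathcal K$, take a nearest cell whose value is within $r/2$ of $u_*$, and replace both values by their mean. We call this an *exchange*. The final result is $u^{n+1}$.

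**Proposition 4.1 (Invariant-domain preserving).** For small $r$ the scheme is well defined and conservative, and $\min_js(u_j^n)$ is nondecreasing in $n$. If $a_j=1+O(\varepsilon)$ and $U_j=u_*+O(\varepsilon)$, each exchange lowers $\sum_ja_j\eta(u_j|U_j)$ by at least $cr^2$.

*Proof.* The two values in an exchange differ by at least $r/2$. Hence $\sum|u_j-u_*|^2$ drops by at least $r^2/8$, and the repair terminates. Likewise $\sum\eta(u_j|u_*)$ drops by $cr^2$, and introducing $a_j$ and $U_j$ changes this by $O(\varepsilon)$.

Both predictors are averages of exact Riemann solutions, in which $s$ is at least its initial minimum. Exchanges are also averages, and $\rho(s-s_{\min})$ is concave. ∎

Both predictors have the form
$$\hat u_j=(\mathcal Hu)_j=\sum_{k=-1}^1M_k(u_{j-k}),\qquad M_k(u)=A_ku+B_kf(u),\tag{4.3}$$
with $\sum A_k=\sum kB_k=1$ and $\sum B_k=\sum kA_k=0$. The eigenvalues $p_k^i=A_k+B_k\lambda_i$ of $M_k'$ are positive near $u_*$, except that one of $M_{\pm1}$ may vanish identically. Only these properties are used below. They are preserved by the reflection $(x,v)\to(-x,-v)$, which interchanges families 1 and 3.

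Write $\Delta\phi_j=\phi_j-\phi_{j-1}$, $D\phi_j=-\sum B_k\phi_{j-k}$ and $\mathcal F[u]_j=M_1(u_j)-M_{-1}(u_{j+1})$. Thus $\mathcal Hu=u-\Delta\mathcal F[u]$. The same formulas apply to functions on $\mathbb R$. As in kinetic flux splittings [Bo], set
$$e_k(u|U)=A_k\eta(u|U)+B_kq(u;U),\qquad\text{so that}\quad\sum e_k=\eta(u|U),\quad\sum ke_k=q(u;U).$$
In error terms, $|z|$ and $|\nabla z|$ denote the maxima of $|z|$ and $|\Delta z|$ over a fixed number of neighbouring cells. The same convention applies to other grid functions.

**Lemma 4.2 (One step).** Let $u_j,U_j=u_*+O(r)$ and $z=u-U$. Put
$$\Xi_j=\sum_ke_k(u_{j-k}|U_{j-k})-\eta\big((\mathcal Hu)_j|(\mathcal HU)_j\big),\qquad \mathcal D_j=\tfrac12\sum_i\sum_{k<l}p_k^ip_l^i\big(z_i(j-k)-z_i(j-l)\big)^2.$$
Then
$$\Xi_j=(1+O(r))\mathcal D_j+\eta''(U_j)DU_j\cdot f(u_j|U_j)+O\big(|\nabla U||\nabla z||z|+|\nabla U|^2|z|^2\big).$$
In particular $\Xi_j\ge0$ when $U$ is constant.

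*Proof.* Regard $\Xi_j$ as a smooth function of $U_j$, $z_j$ and the differences $\nabla U$, $\nabla z$ in the stencil. It vanishes to second order at $(z_j,\nabla z)=0$.

If $\nabla U=0$, then $\Xi_j$ does not depend on the constant $U$ when $u$ is fixed. Taking $U=\hat u_j$ gives $\Xi_j=\sum e_k(u_{j-k}|\hat u_j)$. Now $e_k(u|U)=\frac12\sum_ip_k^i(u-U)_i^2+O(r|u-U|^2)$, so this sum is $(1+O(r))\mathcal D_j$.

Next take $\nabla z=0$ and differentiate in $\nabla U$ at $0$. The variations of the first arguments cancel. By (2.2) and the symmetry of $\eta''M_k'$, the variations of the second arguments give $-\sum B_k\eta''(U_j)(U_{j-k}-U_j)\cdot f(u_j|U_j)$. Taylor's formula gives the remainder. ∎

## 5. The elementary waves

### 5.1. Set up

We use grid units, in which $h=1$. Let $\iota_j^n=1$ if cell $j$ takes part in an exchange in step $n$, and $\iota^n_j=0$ otherwise. Fix a large integer $L$.

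A *front* consists of states $u_\pm=u_*+O(\varepsilon)$ and weights $a_\pm=1+O(\varepsilon)$, with $|a_+-a_-|\lesssim|u_+-u_-|$. A *path* is a real sequence with $|X_{n+1}-X_n|\le1$. Its starting point and starting time are arbitrary, and we label the latter $n=0$. We always write $y=j-X_n$.

The *production* of a family of functions $\mathfrak e_k^n(j,u)$ is
$$\pi_j^n=\sum_k\mathfrak e_k^{n+1}(j,\hat u^n_j)-\sum_k\mathfrak e_k^n(j-k,u^n_{j-k}).$$
The *sharp* family is $a_-e_k(u|u_-)$ for $y<0$ and $a_+e_k(u|u_+)$ for $y\ge0$. We say that the path has *cost* $\mathfrak c_n$ if the sharp production satisfies, for every $N$,
$$\sum_{n<N}\ \sum_{|y|\le10L}(\pi_j^n-r^3\iota_j^n)\le CL^2+\sum_{n<N}(\mathfrak c_n+C/L).\tag{5.1}$$
By Lemma 4.2, every path has cost $C|u_+-u_-|$.

**Lemma 5.1 (Smoothing).** Suppose a family differs from the sharp one by $O(\varepsilon)$, and the absolute values of the difference sum to $O(1/L)$ over $|y|\ge9L$. If its production satisfies (5.1) with $r^3/2$ in place of $r^3$, then (5.1) holds for the sharp family.

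*Proof.* Sum the difference of the two productions over all $j$ and all $n<N$. Without repairs, the sum telescopes to $O(L)$. A repaired cell in the window contributes $O(\varepsilon)\le r^3/2$. The cells outside the window contribute $O(1/L)$ per step. ∎

For a 1-wave of strength $\sigma$ we require
$$K|\sigma|\le a_--a_+\le K^2|\sigma|.\tag{5.2}$$
The corresponding results for 3-waves follow by reflection.

For the next two lemmas, let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $\mathfrak g_k(u)=a_+e_k(u|u_+)-a_-e_k(u|u_-)$. For any numbers $\chi_j^n\in[0,1]$, the family $a_-e_k(u|u_-)+\chi_j^n\mathfrak g_k(u)$ has production
$$\pi_j^n\le-c\mathcal D_j+\sum_k(\chi_j^{n+1}-\chi^n_{j-k})\mathfrak g_k(u^n_{j-k}),\tag{5.3}$$
where $\mathcal D_j$ is formed with the differences of $u^n$.

### 5.2. Expansions and contacts

**Lemma 5.2 (Expansion wave).** Let $u_+=\Psi_1(\sigma)u_-$ with $\sigma\ge0$, and assume (5.2). The path of speed $\lambda=\lambda_1(u_-)$ has cost $C\sigma^2$.

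*Proof.* By (2.2) and (2.3), for $K$ large and $r$ small,
$$\sum_k(k-\lambda)\mathfrak g_k(u)=-(a_--a_+)\big(q(u;u_-)-\lambda\eta(u|u_-)\big)-a_+\sigma\,\ell_1\cdot f(u|u_-)+O(\sigma^2)\le C\sigma^2.$$
Take $\chi_j^n=\chi(y/L)$. The sum of (5.3) over $j$ is at most
$$\sum_jL^{-1}\chi'(y/L)\sum_k(k-\lambda)\mathfrak g_k(u_j^n)+C/L\le C\sigma^2+C/L.$$
Apply Lemma 5.1. ∎

For a contact we follow the numerical mass. Let $N^n(x)$ be continuous, with slope $\rho_j^n$ on $(j-\frac12,j+\frac12)$ and $N^n(X_n)=0$. Subtract from it the piecewise linear function equal to $\mathcal F^\rho[u^n]_j$ at $j+\frac12$. The result $\hat N^n$ has slopes $\hat\rho_j^n$. Define $X_{n+1}$ by $\hat N^n(X_{n+1})=0$. Then $X_{n+1}-X_n=\lambda_2(u_*)+O(r)$.

**Lemma 5.3 (Contact wave).** If $u_+=\Psi_2(\sigma)u_-$ and $a_+/a_-=\theta(u_+)/\theta(u_-)$, this path has cost $0$.

*Proof.* Let $g=e+p\tau-\theta s$. Direct computation gives
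$$\theta_U\,\eta(u|U)=E-v_U\rho v+(\tfrac12v_U^2-g_U)\rho-\theta_U\rho s+p_U.$$
The quantity $\theta_Uq(u;U)$ is the same combination of the fluxes, with constant term $\mu p_Uv_U$. Since $u_\pm$ share $p$ and $v$, we get $\mathfrak g_k(u)=\mathfrak h(u)M_k^\rho(u)$, where $\mathfrak h=O(\varepsilon)$ is smooth and independent of $k$.

Take $\chi_j^n=\chi(N^n(j)/(\rho_*L))$, and let $I_n=\sum_{|y|\le10L}\iota_j^n$. The differences in (5.3) vanish for $|y|>3L$. For $|y|\le3L$ we have $N^{n+1}(j)=\hat N^n(j)+O(I_n)$, and hence
$$\chi_j^{n+1}-\chi^n_{j-k}=\frac{\chi'}{\rho_*L}\big(k\rho_j-f^\rho(u_j)\big)+O\Big(\frac{|\nabla u|+I_n}L+\frac1{L^2}\Big).$$
The leading term cancels in (5.3), because $\sum_k(k\rho-f^\rho)M_k^\rho=0$. The terms $|\nabla u|/L$ are absorbed by $\mathcal D$ using Young's inequality. Thus $\sum_{|y|\le10L}\pi_j^n\le C/L+C\varepsilon I_n$. Apply Lemma 5.1. ∎

### 5.3. The shock profile and its tail

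Let $u_+=\Psi_1(-\sigma)u_-$ with $\sigma\ge L^{-1/2}$, and assume (5.2). Eigenvectors, $\gamma$ and $p_k^i$ are now taken at $u_-$. The shock speed is $\kappa=\lambda_1(u_-)-\gamma\sigma/2+O(\sigma^2)$. With $\langle x\rangle=(1+x^2)^{1/2}$, put
$$b=\tfrac12\sum_{k<l}p^1_kp^1_l(k-l)^2,\quad\beta=\frac{\gamma\sigma}{2b},\quad F(y)=\frac1{1+e^{-\beta y}},\quad m=\sigma F',\quad\omega(y)=\sigma^2\langle\sigma y\rangle^{-4}.$$
We write $\phi\in\mathcal S^k$ if $|\phi^{(l)}(y)|\le C_{l,M}\,\sigma^{k+l}\langle\sigma y\rangle^{-M}$ for all $l$ and $M$.

**Lemma 5.4 (Approximate profile).** There is $\bar U\in u_-+(u_+-u_-)F+\mathcal S^2$ such that $\bar U(\cdot-\kappa)-\mathcal H\bar U=\Delta R_0$ with $R_0\in\mathcal S^{60}$. In particular $\bar U'=-mr_1+O(\sigma\omega)$.

The proof is in Appendix A. The residual $R_0$ is small, but it acts at every step, so it must be removed. For a function on the space-time grid, let $R(n,Y)$ denote its value at time $n$ in the cell with $\lfloor y\rfloor=Y$. Let $\|R\|_{p,q}$ be its norm in $\ell^p_Y(\ell^q_n)$.

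**Lemma 5.5 (Tail).** Let $d=(d_0,\dots,d_L)$ satisfy $\|d\|_{\ell^2}\le1$. Extend it by zero, and let $X_{n+1}-X_n=\kappa+d_n$. There are $W_j^n$, continuous in $d$, such that $\Phi_j^n=\bar U(y)+W_j^n$ satisfies
$$\Phi^{n+1}-\mathcal H\Phi^n=\bar U(y-\kappa-d_n)-\bar U(y-\kappa)+\Delta J+R,$$
$$\|W\|_{2,\infty}+\|J\|_{2,2}+\|R\|_{1,2}\lesssim\sigma^{55}.$$

The proof is in Appendix B. The bound does not depend on the arithmetic nature of $\kappa$.

### 5.4. The stopping rule

Write $[x]=\min(1,\max(0,x))$. For $T\in[0,L]$, set
$$H_n=\sigma^2\min(n,T-n)-1,\qquad\vartheta_j^n=[H_n-|y|-10],$$
$$w=\vartheta W,\qquad U=\bar U(y)+w,\qquad z=u-U.$$
The tail $w$ lives on a triangle and vanishes at $n=0$ and $n=\lceil T\rceil$. For $0\le n<T$,
$$U^{n+1}-\mathcal HU^n=\bar U(y-\kappa-d_n)-\bar U(y-\kappa)+\Delta(\vartheta J)+R^\sharp,\tag{5.4}$$
where $R^\sharp=\vartheta R+R'+R''$ and $R''=(1-\vartheta)\Delta R_0$.

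The commutator $R'$ is $O(|W|+|J|)$. It is supported where $H_n\ge5$ and $\big||y|-H_n\big|\le20$. Each column $Y$ meets this set $O(\sigma^{-2})$ times. It meets $\{\vartheta<1\}$ at most $C\sigma^{-2}\langle Y\rangle$ times. Therefore
$$\|R'\|_{2,2}+\|R''\|_{1,1}\lesssim\sigma^{54}.\tag{5.5}$$

Let $\mathcal W=\{|j-X_0|\le7L\}$. For $0\le n\le L$ this window contains $\{|y|\le5L\}$ and is contained in $\{|y|\le9L\}$. Define
$$\Gamma_n=\sum_{j\in\mathcal W}\big(|\Delta z_j^n|^2+\omega(y)|z_j^n|^2+r^3\iota_j^n\big),\qquad\bar z_n=\sigma^{-1}\sum_{j\in\mathcal W}m(y)\,\ell_1\cdot z_j^n.$$
Then $\bar z_n=O(r)$ and $\sigma\bar z_n^2\lesssim\Gamma_n$. Put $\mathfrak s=\sum_{n\ge0}[T-n]\Gamma_n$. We claim that $(T,d)$ can be chosen so that
$$T>0,\qquad\mathfrak s\le\sigma^{40},\qquad\mathfrak s=\sigma^{40}\ \text{ if }T<L,\qquad d_n=\gamma\bar z_n\ \text{ for }0\le n<T.\tag{5.6}$$

Map $(T,d)$ to $\big(T+\sigma^{40}-\mathfrak s,\ ([T+1-n]\gamma\bar z_n)_n\big)$, and project onto the product of $[0,L]$ and the unit ball. This map is continuous, so Brouwer's theorem gives a fixed point. Since $\mathfrak s=0$ when $T=0$, the first three properties hold there. The unprojected second component has squared norm $O(\sigma^{39}+r^2)<1$. The projection therefore does not change it, and the last property follows.

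We fix this choice and call the steps $0\le n<T$ a *block*.

**Lemma 5.6 (Trace bound).** For every integer $Y\ge0$ and either sign,
$$\mathcal Z(Y):=\sum_{n:\,H_n\ge0}\big|z\big(n,\pm\lfloor\min(Y,H_n)\rfloor\big)\big|^2\le\sigma^{10}.$$

The proof is in Appendix C. The lemma bounds $z$ in $\ell^2$ on each column of the triangle and along its sides. By (5.6), the same bound holds up to a constant at any bounded distance from these sets. Together with Lemma 5.5 and (5.5), it gives
$$\sum_{n<T}\mathcal T_n\lesssim\sigma^{54},\qquad\mathcal T_n:=\sum_j\big(|w|^2|z|^2+|\vartheta J|^2+|R^\sharp|^2+|R^\sharp||z|\big).\tag{5.7}$$

### 5.5. The shock estimate

**Lemma 5.7 (Shock wave).** Let a 1-shock have strength $\sigma\ge L^{-1/2}$ and weights satisfying (5.2). It admits a path with $X_{n+1}-X_n=\kappa+d_n$, $d_n=O(r)$, and cost $-c\sigma d_n^2$.

*Proof.* Consider one block. Use the family $a_j^ne_k(u|U_j^n)$, where $a_j^n=a_-+(a_+-a_-)F(y)$. Its production is $\pi=\mathrm I+\mathrm{II}+\mathrm{III}$, with
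$$\mathrm I=-a_j^{n+1}\Xi_j,\qquad\mathrm{II}=\sum_k(a_j^{n+1}-a^n_{j-k})e_k(u^n_{j-k}|U^n_{j-k}),$$
$$\mathrm{III}=a_j^{n+1}\big(\eta(\hat u^n_j|U_j^{n+1})-\eta(\hat u^n_j|(\mathcal HU^n)_j)\big).$$
We sum over $|y|\le10L$. We write $\mathrm{Err}$ for any quantity bounded by
$$C\big(r\Gamma_n+(\Gamma_n\mathcal T_n)^{1/2}+\mathcal T_n+1/L\big).$$
For $|y|\ge4L$, every term other than $\mathcal D$ is $O(\omega)$, and these terms sum to $O(1/L)$.

*The term I.* We have $|\nabla U|\lesssim\omega+|w|$ and $DU=-mr_1+O(\sigma\omega)+Dw$. After summation by parts, the contribution of $Dw$ in Lemma 4.2 is at most
$$C\sum|w|\big(|z||\nabla z|+(\omega+|w|)|z|^2\big)=\mathrm{Err}.$$
By (2.3), with $C_0$ independent of $K$,
$$\sum\mathrm I\le-\tfrac9{10}\sum\mathcal D+\sum m\big(\tfrac\gamma2z_1^2+C_0|z_\perp||z|\big)+\mathrm{Err}.$$

*The term II.* Shift the index and expand the weight. By (5.2) and (2.3), with $c_0>0$ independent of $K$,
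$$\sum\mathrm{II}=-\frac{a_--a_+}\sigma\sum m\big(q(u;U)-(\kappa+d_n)\eta(u|U)\big)+\mathrm{Err}\le-c_0K\sum m|z_\perp|^2+\mathrm{Err}.$$

*The term III.* Let $\mathfrak r=U^{n+1}-\mathcal HU^n$. By (2.2),
$$\mathrm{III}=-a\,\eta''(U)\,\mathfrak r\cdot z+O\big(|\mathfrak r|(|\nabla z|+|\nabla U||z|)+|\mathfrak r|^2\big).$$
Insert (5.4). The term $R^\sharp$ contributes $\mathrm{Err}$, and so does $\Delta(\vartheta J)$ after summation by parts. The remaining part of $\mathfrak r$ is $d_nmr_1+O(|d_n|\sigma\omega)$. Since $\sigma d_n^2\lesssim\Gamma_n$, we have
$$|d_n|\sum_{\mathcal W}\omega|z|\lesssim\Gamma_n,\qquad |d_n|\sum_{\mathcal W}\omega|\Delta z|\lesssim\sigma\Gamma_n,\qquad d_n^2\sum\omega^2\lesssim\sigma^2\Gamma_n.$$
Hence $\sum\mathrm{III}=-\gamma\sigma\bar z_n^2+\mathrm{Err}$.

*The Poincaré inequality.* As in [KV], we use the spectral gap of the Legendre operator:
$$\int_0^1Z^2\,dF-\Big(\int_0^1Z\,dF\Big)^2\le\frac12\int_0^1F(1-F)|\partial_FZ|^2\,dF=\frac1{2\beta}\int_{\mathbb R}|Z'(y)|^2\,dy.$$
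Let $Z$ interpolate $\frac12(z_1(j)+z_1(j+1))$ linearly for $|y|\le4L$, and let it be constant beyond. The definitions of $\mathcal D$ and $b$ give $\sum\mathcal D\ge b\int|Z'|^2dy$. Since $m\lesssim\sigma^2$ and $|m'|\lesssim\sigma m$,
$$\sigma\int Z^2dF=\sum mz_1^2+\mathrm{Err},\qquad\sigma\Big(\int Z\,dF\Big)^2=\sigma\bar z_n^2+\mathrm{Err}.$$
As $2b\beta=\gamma\sigma$, it follows that
$$\sum\mathcal D\ge\gamma\Big(\sum mz_1^2-\sigma\bar z_n^2\Big)-\mathrm{Err}.$$

*Conclusion.* Apply the last inequality to $\frac8{10}\sum\mathcal D$, and choose $K$ large. We obtain
$$\sum\pi\le-\tfrac1{10}\sum\mathcal D-c\sum m|z|^2+\mathrm{Err}.$$
For $j\in\mathcal W$ we have
$$|z_j|^2\lesssim\sigma\sum_{|y|\le1/\sigma}|z|^2+(|y|+\sigma^{-1})\sum_{\mathcal W}|\Delta z|^2.$$
Multiplying by $\omega$ and summing gives $\sum_{\mathcal W}\omega|z|^2\lesssim\sum_{\mathcal W}(m|z|^2+|\Delta z|^2)$. Thus, for small $r$,
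$$\sum_{|y|\le10L}(\pi_j^n-\tfrac12r^3\iota_j^n)\le-2c\,\Gamma_n+C\mathcal T_n+C/L.$$

Sum over the block and use (5.7). If $T<L$, then $\sum\Gamma_n\ge\sigma^{40}$, so $c\sum\Gamma_n$ absorbs $C\sigma^{54}$. If $T=L$, the terms $C/L$ absorb it. In both cases the total is at most $\sum_{n<T}(-c\Gamma_n+C/L)$, and $\Gamma_n\gtrsim\sigma d_n^2$.

Blocks can be concatenated because $w$ vanishes at their ends. An unfinished block contributes $O(L^2)$. Lemma 5.1 completes the proof. ∎

## 6. The error estimate

Let $u_0$ have total variation at most $\varepsilon$. Suppose that $u_0$ and $u_h^0$ equal $u_*$ outside $[-x_0,x_0]$. Fix a final time $t_f$, and put
$$\delta=h^{1/20}+\|u_h^0-u_0\|_{L^2}^2,\qquad L=\lceil\delta^{-6}\rceil.$$
Suppose for now that $\delta$ is small. Constants multiplying powers of $\delta$ may depend on $x_0$, $t_f$ and $r$. We continue to use grid units.

### 6.1. The comparison function

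We construct a piecewise constant function $\psi$. Its fronts are elementary waves and *collectors*. A collector has an arbitrary jump, moves with speed $1$, and counts as a front of family 4. It plays the role of the nonphysical fronts of [Br].

Initially, place collectors at spacing $\delta/h$ across $|x|\le(x_0+3t_f+2)/h$. Between consecutive collectors, let $\psi$ take a value of $u_0$ from that interval. We allow four operations.

1. Two adjacent waves, with the higher family on the left, are interchanged. They keep their strengths.
2. Two adjacent waves of the same family, not both expansions, are merged. Their strengths are added. Waves of strength zero are retained, and acoustic ones count as expansions.
3. A collector is interchanged with the wave on its right. The wave keeps its strength, and the outer states are unchanged.
4. As soon as the jump of a collector exceeds $\delta^2$, its Riemann problem is solved. The resulting waves are inserted on its left, so that its jump becomes zero. Expansions are split into the fewest equal pieces of strength at most $\delta^2$.

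After operation 1 or 2, the states are recomputed from left to right with unchanged strengths, up to the next collector. That collector takes up the discrepancy.

Let $\mathcal V$ be the total strength created so far by operation 4. Let $V(x)$ be the total strength of the 1-waves to the right of $x$ and the 3-waves to its left. The weight is
$$a=\frac{\theta(\psi)}{\theta(u_*)}\exp\big(K^{3/2}(V(x)-\mathcal V)\big).$$
For large $K$ and small $\mathcal V$ it satisfies (5.2), its mirror image, and the hypothesis of Lemma 5.3.

Initially and after each operation, we apply operation 4 where needed. We then push the fronts to the right, in order, until all gaps are at least $60L$, and start new paths for all of them. Expansions, contacts and shocks of strength at least $\delta^3$ follow Lemmas 5.2, 5.3 and 5.7. Weaker shocks move with their exact speed.

An *event* occurs when a gap falls below $30L$. Waves of family $i$ have speed $\lambda_i(u_*)+O(r)$, and adjacent expansions of one family do not approach each other. Hence one of operations 1–3 applies to that pair, and we perform it.

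**Lemma 6.1 (Strength and number of fronts).** We have $\mathcal V+\mathrm{TV}(\psi)\lesssim\varepsilon$. The sum of $|\sigma\sigma'|$ over operations 1 and 2, excluding mergers of contacts, is $O(\varepsilon^2)$. There are $O(\delta^{-2})$ fronts and $O(\delta^{-4})$ events.

*Proof.* Let $Q$ be Glimm's interaction potential. It is the sum of $|\sigma\sigma'|$ over pairs of waves that either have the higher family on the left, or have the same family and include a shock. Each operation counted in the statement lowers $Q$ by at least $|\sigma\sigma'|$. Creation raises $Q$ by at most $\mathcal V^2$ in total. Thus the sum in the statement is at most $\mathcal V^2$.

By (3.1), each such operation adds at most $Ce^{C\mathcal V}|\sigma\sigma'|$ to the jump of a collector. Merging contacts adds nothing. Operation 3 multiplies the size of the jump by at most $1+C|\sigma|$, and each collector crosses a total strength of at most $\mathcal V$. So the jumps present in collectors, together with those already resolved, sum to at most $Ce^{C\mathcal V}(\varepsilon+\mathcal V^2)$. Induction on the operations gives $\mathcal V+\mathrm{TV}(\psi)\lesssim\varepsilon$.

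Resolving a jump of size $\jmath>\delta^2$ creates $O(\jmath/\delta^2)$ waves. This bounds the number of fronts, and hence the number of mergers. Each interchange removes one pair with the higher family on the left, and only $O(\delta^{-4})$ such pairs are ever created. ∎

An event displaces each front by $O(\delta^{-2}L)$. The total displacement of a front is therefore $O(\delta^{-12})$, which is much smaller than $\delta/h$. Up to time $t_f/h$, every wave thus has a collector within $O(\delta/h)$ on its right. The changes of $\psi$ at all events sum in $L^1$ to
$$O(\delta^{-12})+O(\delta/h)\sum|\sigma\sigma'|=O(\delta/h).\tag{6.1}$$

### 6.2. The relative entropy estimate

Put $\mathcal E^n=\sum_ja(n,j)\,\eta(u_j^n|\psi(n,j))$.

**Lemma 6.2 (Distance to the comparison function).** Up to time $t_f/h$,
$$\max_n\mathcal E^n+\#\{\text{exchanges}\}+\sum_n\sum_{\rm shocks}|\sigma|d_n^2\lesssim\delta/h.$$

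*Proof.* Initially $\mathcal E^0\lesssim\delta/h$. Apart from the displacements of fronts, $V(x)-\mathcal V$ does not increase at events. By (6.1), events therefore raise $\mathcal E$ by $O(\delta/h)$ in total.

Between events, $\mathcal E^{n+1}-\mathcal E^n$ is the sum of the sharp productions and the effect of the repair. The windows of different fronts are disjoint, and the production is nonpositive outside them. By Proposition 4.1, each exchange gains $cr^2$. Half of this gain pays for the terms $r^3\iota$ in (5.1).

The remaining costs per step are:

- $O(\delta^2)$ for all expansions;
- $O(\delta^{-2}\cdot\delta^3)$ for the weak shocks;
- $O(\delta^{-1}\cdot\delta^2)$ for the collectors;
- $O(\delta^{-2}/L)$ for the terms $C/L$.

Their sum is $O(\delta)$. The other shocks have the negative cost of Lemma 5.7. Finally, the term $CL^2$ is paid once per front and per event. It contributes $O(\delta^{-18})$, which is $O(\delta/h)$ because $h\le\delta^{20}$. ∎

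### 6.3. The main result

**Theorem 6.3 (A priori error estimate).** Let Assumption 2.1 hold, and use the scheme of Section 4 with predictor (4.1) or (4.2). For every sufficiently small $r$ there is $\varepsilon>0$ with the following property.

Let $\mathrm{TV}(u_0)\le\varepsilon$, let $u_h^0$ take values in $\mathcal K$, and let both equal $u_*$ outside $[-x_0,x_0]$. Let $u(t)=\mathsf S_tu_0$ be the entropy solution. For every $t_f$ there is a constant $C$, depending on the data only through $x_0$, such that for all $h\le1$,
$$\max_{nh\le t_f}\|u_h^n-u(nh)\|_{L^1(\mathbb R)}\le C\delta^{1/3},\qquad\delta=h^{1/20}+\|u_h^0-u_0\|_{L^2}^2.$$
At most $C\delta/h$ exchanges occur up to time $t_f$.

In particular, if $u_h^0$ consists of the cell averages of $u_0$, the error is $O(h^{1/60})$. The repair then acts in at most a fraction $O(h^{1/20})$ of the time steps.

*Proof.* Lemma 4.2 and Proposition 4.1, with $a=1$ and $U=u_*$, bound the number of exchanges by $C/h$. Each step or exchange enlarges the interval supporting $u^n-u_*$ by $O(1)$ cells. That interval therefore has $O(1/h)$ cells. This proves the theorem when $\delta$ is not small. For small $\delta$, Lemma 6.2 bounds the exchanges and gives, in grid units,
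$$\|u^n-\psi(n)\|_{L^1}\lesssim\delta^{1/2}/h.$$

It remains to compare $\psi$ with the entropy solution. Lemma 6.2 does not control the speeds of the contacts, so we first average their paths. Put $\ell=\delta^{1/3}/h$. For each contact $\alpha$ ever created, let $\sigma_\alpha$ be its strength at birth. Let $X_\alpha$ be the position of the front that contains it.

An acoustic wave, followed through its mergers, moves relative to $X_\alpha$ in one direction at a speed bounded below. The only exceptions are displacements totalling $O(\delta^{-12})\lesssim\ell$. It thus spends $O(\ell)$ steps within $C\ell$ of $X_\alpha$. The strength of a merged wave is at most the sum of the birth strengths, and the collectors have total jump $O(\delta)$. Hence, if $V_\alpha^n$ is the total jump of the non-contact fronts within $C\ell$ of $X_\alpha$,
$$\sum_nV_\alpha^n\lesssim\ell.\tag{6.2}$$

Let $N^n$ and $\hat N^n$ be the mass functions of Section 5.2 for this front. Start $Y_\alpha$ at the birth position, and define $Y_\alpha^{n+1}$ by
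$$\int_{|x-Y_\alpha^{n+1}|\le\ell}\hat N^n\,dx=\int_{|x-Y_\alpha^n|\le\ell}N^n\,dx.$$
The mean of $N^n$ over the interval centred at $Y^n_\alpha$ is initially $O(\ell)$. It changes only by $O(1)$ per exchange and per unit of displacement of $X_\alpha$ at events. It therefore remains $O(\ell)$, and so
$$|Y_\alpha-X_\alpha|\lesssim\ell.$$
Moreover, $Y_\alpha^{n+1}-Y_\alpha^n$ is the mass-weighted mean of $\lambda_2(u^n)$ over this interval, up to $O(1/\ell)$. Since $\lambda_2(\psi)$ does not jump at contacts,
$$\big|Y_\alpha^{n+1}-Y_\alpha^n-\lambda_2(\psi(n,Y^n_\alpha))\big|\lesssim(\mathcal E^n/\ell)^{1/2}+V_\alpha^n+1/\ell\lesssim\delta^{1/3}+V_\alpha^n.\tag{6.3}$$

Interpolate all paths linearly in time, and set
$$\tilde\psi=\Psi_2(\varsigma)\psi,\qquad\varsigma(t,x)=\sum_\alpha\sigma_\alpha\big(\mathbf 1_{x>Y_\alpha}-\mathbf 1_{x>X_\alpha}\big).$$
This moves each contact from $X_\alpha$ to $Y_\alpha$. We have $\mathrm{TV}(\tilde\psi)\lesssim\varepsilon$ and $\|\tilde\psi-\psi\|_{L^1}\lesssim\ell$. Apply Lemma 3.1 to $\tilde\psi$. In grid units, the contributions are as follows.

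- The initial error, the changes at events, the collectors and the terms $\sigma^2$ contribute $O(\delta^{1/2}/h)$.
- The shifts of the shocks contribute $\sum_n\sum|\sigma||d_n|\lesssim\delta^{1/2}/h$, by Lemma 6.2 and the Cauchy–Schwarz inequality.
- The contacts contribute $O(\ell)$, by (6.2) and (6.3).
- By (3.1), the change of entropy at an acoustic wave adds $O(|\sigma||\varsigma|)$ to its error. Only contacts within $C\ell$ contribute to $\varsigma$, so (6.2) bounds the total by $O(\ell)$.

The sum is $O(\ell)$. Returning to the original variables multiplies it by $h$, which gives $O(\delta^{1/3})$. ∎

## 7. Conclusion

An explicit, conservative scheme that preserves the minimum entropy principle converges at fixed CFL number, with an algebraic rate, to the small-BV entropy solution of the full Euler system. The result holds for every equation of state satisfying Assumption 2.1. It does not require the discrete solution, or even its initial datum, to have uniformly bounded variation. We have not determined the optimal exponent, shown that the repair can be omitted, or treated locally varying wave speeds such as those of [CT].

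## Appendix A. The approximate profile

*Proof of Lemma 5.4.* Let $\mathcal J$ be convolution with a real Schwartz function whose Fourier transform equals $(1-e^{-i\kappa\xi})/(1-e^{-i\xi})$ for $|\xi|\le1$. Put
$$\mathcal R[U]=\mathcal F[U]-\mathcal JU-f(u_-)+\kappa u_-.$$
If $U$ has spectrum in $[-1,1]$, then $U(\cdot-\kappa)-\mathcal HU=\Delta\mathcal R[U]$.

Let $U_0=u_-+(u_+-u_-)F$. Let $\mathsf B=M_{-1}'+\frac12\lambda_1(1-\lambda_1)$, evaluated at $u_-$. This matrix is diagonal in the eigenbasis, and $\mathsf Br_1=br_1$. Taylor expansion and the Rankine–Hugoniot relation give
$$\mathcal R[U_0]\in-\tfrac12\sigma^2F(1-F)f''(u_-)[r_1,r_1]+bm\,r_1+\mathcal S^3.$$
By the choice of $\beta$, this lies in $\mathcal S^2$ and its first component lies in $\mathcal S^3$.

Suppose $U\in U_0+\mathcal S^2$ and $\mathcal R[U]\in\mathcal S^k$, with first component in $\mathcal S^{k+1}$, where $k\ge2$. For $\phi\in\mathcal S^k$,
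$$\mathcal R[U+\phi]-\mathcal R[U]\in(f'(u_-)-\kappa)\phi-\sigma Ff''(u_-)[r_1,\phi]-\mathsf B\phi'+\mathcal S^{k+2}.$$
For $i=2,3$ choose $\phi_i=-\mathcal R_i[U]/(\lambda_i-\kappa)$. Cancelling the first component modulo $\mathcal S^{k+2}$ then requires
$$b\phi_1'-\gamma\sigma(\tfrac12-F)\phi_1=g$$
for a known $g\in\mathcal S^{k+1}$. The function $\phi_1=m\int_0^yg/(bm)$ solves this equation. It belongs to $\mathcal S^k$, because $m(y)/m(x)\lesssim e^{-\beta|y-x|}$ for $x$ between $0$ and $y$. Thus $U+\phi$ satisfies the hypothesis with $k+1$.

Iterate up to $k=60$. Finally, apply a smooth even Fourier multiplier that is supported in $[-1,1]$ and equals $1$ near $0$. This changes $U$ by an element of every $\mathcal S^k$. ∎

## Appendix B. The tail

*Proof of Lemma 5.5.* Write $\mathcal F[\bar U+W]=\mathcal F[\bar U]+\mathcal AW+\mathcal N(W)$, where $\mathcal A$ is the linearization. In Steps 1 and 2, functions of $y\in\mathbb R$ take values in $\mathbb B^3$, where $\mathbb B$ is any complex Banach space with an invertible isometry $S$. Define
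$$\mathcal LP=SP(\cdot-\kappa)-P+\mathcal A\Delta P=SP(\cdot-\kappa)-\sum_kC_kP(\cdot-k),$$
where $C_1=M_1'(\bar U)$, $C_{-1}=M_{-1}'(\bar U(\cdot+1))$ and $C_0=\mathrm{Id}-C_1-C_{-1}$. Let $\mathcal L^\pm$ be the same operator with $\bar U$ replaced by $u_\pm$. On the $i$th eigencomponent its symbol is $e^{-i\kappa\xi}(S-\Lambda(\xi))$, where
$$\Lambda(\xi)=\sum_kp_k^i(u_\pm)e^{-i(k-\kappa)\xi}=e^{-i\mathsf c\xi}+O(\xi^2),\qquad\mathsf c=\lambda_i(u_\pm)-\kappa.$$
We have $\sigma\lesssim|\mathsf c|\le2$, and $|\Lambda(\xi)|\le1-c\xi^2$ for $|\xi|\le6$.

**Step 1: a weighted solution.** We show that $\mathcal LP=g$ has a solution, linear in $g\in L^1$, with
$$\int\omega\|P\|\,dy\lesssim\|g\|_{L^1}.\tag{B.1}$$
Define $\mathsf T$ by $(\mathsf TP)(\cdot-\kappa)=\sum C_kP(\cdot-k)$, and put $P_i=\ell_i(\bar U)\cdot P$. Following the idea of Goodman's weights [Go], set
$$\|P\|_*=\sum_i\int\mathsf a_i\|P_i\|\,dy,\qquad\mathsf a_1=1-\epsilon_1\langle\sigma y\rangle^{-3},\qquad\mathsf a_2=\mathsf a_3=\epsilon_2-K_1\int_{-\infty}^y\omega.$$
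In the triangle inequality for $\|\mathsf TP\|_*$, the coefficient of $\|P_l(y)\|$ is $\sum_{i,k}\mathsf a_i(y+k-\kappa)|c^k_{il}|$, where
$$c^k_{il}=\ell_i(\bar U(y+k-\kappa))\cdot C_k(y+k)\,r_l(\bar U(y))=\delta_{il}\,p_k^l(\bar U(y))+O(\omega).$$
The diagonal entries are nonnegative. We have $\sum C_k(y+k)=\mathrm{Id}+f'(\bar U(y+1))-f'(\bar U(y))$ and $\sum(k-\kappa)p_k^1=O(\sigma)$. It follows that $\sum_kc^k_{11}=1-\gamma m+O(\sigma\omega)$. Up to $O(\sigma\omega)$, the coefficient therefore exceeds $\mathsf a_l$ by at most
$$\begin{cases}-\gamma m\,\mathsf a_1+\gamma\sigma(\tfrac12-F)\mathsf a_1'+C\epsilon_1\omega/\langle\sigma y\rangle+C\epsilon_2\omega,&l=1,\\-cK_1\omega+C\omega,&l=2,3.\end{cases}$$

In the first line, the second term is nonpositive. For large $|\sigma y|$ it is below $-c\epsilon_1\omega$ and dominates the third term. For bounded $|\sigma y|$, the first term dominates the third if $\epsilon_1$ is small. Choose $\epsilon_1$ small, then $\epsilon_2\ll\epsilon_1$, and $K_1$ large. For small $\sigma$ this gives
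$$\|\mathsf TP\|_*\le\|P\|_*-c\int\omega\|P\|\,dy.$$
Hence $P=\sum_{n\ge0}S^{-n-1}\mathsf T^n\big(g(\cdot+\kappa)\big)$ converges in $L^1(\omega\,dy)$ and satisfies (B.1).

Put $P_+=FP$ and $P_-=(1-F)P$. The resulting commutators have coefficients $O(\omega/\sigma)$. Therefore
$$\mathcal L^\pm P_\pm=g_\pm,\qquad\|g_\pm\|_{L^1}\lesssim\sigma^{-1}\|g\|_{L^1}.\tag{B.2}$$

**Step 2: removing high frequencies.** Suppose $g$ has spectrum in $[-4,4]$. Let $\Pi$ have a smooth even symbol that equals $1$ on $[-5,5]$ and is supported in $[-6,6]$. We claim that
$$\mathcal L\Pi P=g+\tilde g,\qquad\|\tilde g\|_{W^{5,1}}\lesssim\sigma\|g\|_{L^1}.\tag{B.3}$$
Indeed, $\tilde g=-\sum[C_k,\Pi]P(\cdot-k)$. Since $C_k'\in\mathcal S^2$, Taylor expansion gives $[C_k,\Pi]P=C_k'\,\Pi_1P$ up to a term of $W^{5,1}$ norm $O(\sigma\int\omega\|P\|)$. Here the symbol of $\Pi_1$ is a multiple of the derivative of the symbol of $\Pi$. It is supported in $5\le|\xi|\le6$.

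On that set $|\Lambda|\le1-c$, so $(\mathcal L^-)^{-1}\Pi_1$ has a uniformly Schwartz kernel. Since $\Pi_1g=0$,
$$\Pi_1P=(\mathcal L^-)^{-1}\Pi_1(\mathcal L^--\mathcal L)P.$$
The coefficients of $\mathcal L^--\mathcal L$ are $O(\sigma)$. Thus $\Pi_1P$ and its derivatives are $O(\sigma\|g\|_{L^1})$ in $L^1(\omega\,dy)$, which proves (B.3).

**Step 3: one time frequency.** Let $\mathbb B_0$ be the algebra of sequences on $\mathbb Z$ with norm $\|a\|_{\ell^\infty}+\|a_{n+1}-a_n\|_{\ell^2}$. Let $(Sa)_n=e^{i\alpha}a_{n+1}$, with $|\alpha|\le\pi$.

Let $Q$ be convolution in $n$ with symbol $\phi(\nu/\alpha)$. Here $\phi$ is smooth, even, supported in $(-\frac13,\frac13)$ and equal to $1$ near $0$. Put $Q=0$ if $\alpha=0$. For $\alpha\ne0$, the kernel of $Q$ has sum $1$, bounded $\ell^1$ norm, and first absolute moment $O(1/|\alpha|)$. Hence $(S-\mathrm{Id})(\mathrm{Id}-Q)$ maps $\mathbb B_0$ to $\ell^2$, uniformly in $\alpha$.

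Let $P^S$ and $P^{\rm Id}$ be the solutions of Step 1 for the isometries $S$ and $\mathrm{Id}$. Set
$$W=Q\,\Delta\Pi P^S+(\mathrm{Id}-Q)\Delta\Pi P^{\rm Id}.$$
Then
$$SW(\cdot-\kappa)-W+\Delta\mathcal AW=\Delta(g+\tilde g)+R,\tag{B.4}$$
where $\tilde g$ obeys the bound in (B.3) and $R=(S-\mathrm{Id})(\mathrm{Id}-Q)\Delta\Pi P^{\rm Id}(\cdot-\kappa)$. We claim that, uniformly in $\alpha$,
$$\|W\|_{L^2(\mathbb B_0)}+\|R\|_{L^1(\ell^2)}\lesssim\sigma^{-4}\|g\|_{L^1(\mathbb B_0)}.\tag{B.5}$$

For $|\nu'|\le4\pi/3$ and $|\xi|\le6$, put $\mathsf d=e^{i\nu'}-\Lambda(\xi)$. We have $|\mathsf d|\ge1-|\Lambda|\gtrsim\xi^2$, and hence also $|e^{i(\nu'+\mathsf c\xi)}-1|\lesssim|\mathsf d|$. Thus
$$|\mathsf d|\gtrsim\xi^2+|\nu'+\mathsf c\xi|\gtrsim\xi^2+\nu'^2.\tag{B.6}$$

By (B.2), $\Delta\Pi P_\pm^{\rm Id}$ is obtained from $g_\pm$ by the multiplier $\hat\Pi(\xi)e^{i\kappa\xi}(1-e^{-i\xi})/\mathsf d$, with $\nu'=0$. This multiplier and its derivative are $O(\sigma^{-2})$. Its kernel therefore has norm $O(\sigma^{-2})$ in $L^1\cap L^2$. This bounds $R$ and the second part of $W$.

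For the first part, the multiplier is
$$\mathfrak m(\nu,\xi)=\phi(\nu/\alpha)\,\hat\Pi(\xi)e^{i\kappa\xi}(1-e^{-i\xi})/\mathsf d,\qquad\nu'=\alpha+\nu.$$
Let $\mathsf k(n,y)$ be its kernel, and let $\mathsf Z=\partial_\nu-\mathsf c^{-1}\partial_\xi$. Use the Cauchy–Schwarz inequality with the weight $\langle\alpha(n-y/\mathsf c)\rangle$, and then Plancherel's identity:
$$\|\mathsf k\|_{L^2_y(\ell^1_n)}\lesssim|\alpha|^{-1/2}\big(\|\mathfrak m\|_{L^2}+|\alpha|\,\|\mathsf Z\mathfrak m\|_{L^2}\big).$$
On the support of $\mathfrak m$ we have $\mathsf Z\mathsf d=O(|\alpha|+|\xi|/|\mathsf c|)$, and $|\alpha\xi|\lesssim|\mathsf d|$ by (B.6). Consequently
$$|\mathfrak m|+|\alpha||\mathsf Z\mathfrak m|\lesssim\frac{|\alpha|+|\xi|}{|\mathsf c||\mathsf d|}\lesssim\frac1{\mathsf c^2}\Big(1+\frac{|\alpha|}{\alpha^2+|\nu'+\mathsf c\xi|}\Big).$$
The square of the right side has integral $O(|\mathsf c|^{-5})$ over $|\xi|\le6$. The variable $\nu$ ranges over an interval of length at most $|\alpha|$. So $\|\mathsf k\|_{L^2(\ell^1)}\lesssim\sigma^{-5/2}$. Young's inequality and (B.2) give (B.5).

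**Step 4: all frequencies.** Let $\mathbb B$ be the algebra of series $a(\varphi)=\sum_la_le^{2\pi il\varphi}$, with norm $\sum(1+|l|)^2\|a_l\|_{\mathbb B_0}$. The *value of $a$ at time $n$* is the $n$th term of the sequence $a(\kappa n)$. Let $S$ shift $n$ by $1$ and $\varphi$ by $\kappa$.

Apply Step 3 to each coefficient, with $\alpha\equiv2\pi l\kappa$ modulo $2\pi$. We obtain linear maps $g\mapsto W,\tilde g,R$ that satisfy (B.4) and the bounds in (B.3) and (B.5), with $\mathbb B$ in place of $\mathbb B_0$. The bound on $R$ holds for its sequence of values. These maps preserve real elements.

Smooth functions $\mathsf F$ act on the real elements of $\mathbb B$, boundedly on bounded sets. Indeed, $\mathsf F(a)$ belongs to $C^2(\mathbb R/\mathbb Z;\mathbb B_0)$, so its Fourier coefficients are summable. The same holds for $\mathsf F'(a)$ and $\mathsf F''(a)$, and hence for $\partial_\varphi^2\mathsf F(a)=\mathsf F''(a)[a',a']+\mathsf F'(a)a''$.

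The function $\mathcal N$ is quadratic with smooth coefficients. For small real $W,W'$ with spectrum in $[-6,6]$, Bernstein's inequality therefore gives
$$\|\mathcal N(W)-\mathcal N(W')\|_{W^{5,1}(\mathbb B)}\lesssim\big(\|W\|_{L^2(\mathbb B)}+\|W'\|_{L^2(\mathbb B)}\big)\|W-W'\|_{L^2(\mathbb B)}.$$

**Step 5: the nonlinear problem on the grid.** Choose a real Schwartz function $\Upsilon$ with spectrum in $[-4,4]$ and $\Upsilon(j)=\delta_{j0}$ for $j\in\mathbb Z$. Define
$$\mathcal Ig=\sum_le^{2\pi il(X_n-\kappa n+\varphi)}\;\Upsilon*(e^{2\pi ily}g).$$
The first factor has norm $O(\langle l\rangle^3)$ in $\mathbb B$, because $\|d\|_{\ell^2}\le1$. The second has $L^1$ norm $O(\langle l\rangle^{-5}\|g\|_{W^{5,1}})$. So $\mathcal I:W^{5,1}(\mathbb B)\to L^1(\mathbb B)$ is bounded and depends continuously on $d$. By Poisson summation, its value at time $n$ is $\sum_jg^n(j-X_n)\Upsilon(y-j+X_n)$. Thus $\mathcal Ig$ and $g$ agree at the grid points $y=j-X_n$.

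Consider the equation
$$g=-\mathcal I\big(R_0+\mathcal N(W[g])+\tilde g[g]\big)$$
for real $g$ with spectrum in $[-4,4]$. Its right side is a contraction on a ball of radius $C\sigma^{59}$ in $L^1(\mathbb B)$. The fixed point is continuous in $d$, and $\|W\|_{L^2(\mathbb B)}+\|R\|_{L^1(\ell^2)}\lesssim\sigma^{55}$.

Set $W_j^n=W^n(j-X_n)$. The function $g+\tilde g+R_0+\mathcal N(W)$ vanishes on the grid. By (B.4) and Lemma 5.4,
$$\Phi^{n+1}-\mathcal H\Phi^n=(\bar U+W^{n+1})(y-\kappa-d_n)-(\bar U+W^{n+1})(y-\kappa)+R.$$
The spectrum of $W$ lies in $[-6,6]$, and $6<2\pi$. So the difference of the two values of $W^{n+1}$ equals $\Delta J$, where $J$ is $d_n$ times the convolution of $W^{n+1}$ with a uniformly Schwartz function.

Finally, the supremum over a unit interval of a function with spectrum in $[-6,6]$ is bounded by the convolution of its modulus with $C\langle y\rangle^{-2}$. Minkowski's inequality then converts the integral bounds into the grid bounds of the lemma. ∎

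## Appendix C. The trace bound

*Proof of Lemma 5.6.* We treat $y\ge0$, and take components, $\lambda_i$ and $p_k^i$ at $u_+$. The other side is the same with $u_-$. All times below satisfy $0\le n\le T-1$. By (5.6), $\sum\Gamma_n\le\sigma^{40}$, no cell of $\mathcal W$ is repaired, and $|d_n|\le\sigma^2$. Moreover,
$$|z(n,0)|^2\lesssim\sigma^{-2}\Gamma_n,\qquad|z(n,Y)-z(n,Y')|^2\le|Y-Y'|\,\Gamma_n.\tag{C.1}$$
In particular $\mathcal Z(0)\lesssim\sigma^{38}$. We argue by induction on $Y$. If the bound holds below $Y$, then (C.1) gives $\mathcal Z(Y)\le3\sigma^{10}$.

Put $Y_n=\min(Y,H_n)$ and $\phi_j^n=\mathbf 1_{y\ge0}\,\chi(\sigma^2(Y_n-y))$. Let $\Omega$ consist of the grid points within a fixed distance of the support of $\phi$. Let $\Omega_0\subset\Omega$ consist of those with $|y|\le C$ or $|y-Y_n|\le\sigma^{-2}+C$, so that $\phi=1$ near $\Omega\setminus\Omega_0$. By the induction hypothesis and (C.1), $z$ has $\ell^2$ norm $O(\sigma^5)$ on every column of $\Omega$, and
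$$\sum_{\Omega_0}|z|^2\lesssim\sigma^{-2}\mathcal Z(Y)+\sigma^{36}\lesssim\sigma^8.\tag{C.2}$$

**Step 1: a balance law for each family.** Let $R^\flat=R^\sharp+\bar U(y-\kappa-d_n)-\bar U(y-\kappa)$. Define
$$\Theta_0=|\nabla z|+|U-u_+||z|+|\vartheta J|+|R^\flat|,\qquad\Theta=\Theta_0+\sum_{i\ne l}|z_iz_l|+|z|^3.$$
On $\Omega$ we have $|\bar U-u_+|\lesssim\omega^{1/2}$. The column bound, Lemma 5.5 and (5.5) give
$$\sum_\Omega\big(\Theta_0^2+|z||R^\flat|\big)\lesssim\sigma^{40}.\tag{C.3}$$

By (5.4),
$$z_j^{n+1}=\sum_kM_k'(u_+)z^n_{j-k}-D\big(f(u)-f(U)-f'(u_+)z\big)-\Delta(\vartheta J)-R^\flat.$$
In particular $z^{n+1}-z^n=O(\Theta_0)$. The argument of $D$ is a linear combination of the squares $z_l^2$, plus $O(\Theta)$.

Square the $i$th component. We use three facts:

- $z_iD(z_i^2)=\frac23D(z_i^3)+O(\Theta_0^2)$;
- $z_iD(z_l^2)=O(\Theta\Theta_0)$ for $l\ne i$;
- $z_i\Delta g=\Delta(z_ig)+O(\Theta\Theta_0)$ whenever $g=O(\Theta)$.

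Since $D$ is $\Delta$ composed with an average, we obtain
$$(z_i^2)_j^{n+1}-\sum_kp_k^i(z_i^2)^n_{j-k}+\Delta\mathfrak f_i=O\big(\Theta\Theta_0+|z||R^\flat|\big),\qquad|\mathfrak f_i|\lesssim|z_i|^3+|z_i|\Theta+\Theta^2.\tag{C.4}$$

**Step 2: the bilinear estimate.** We show that $\mathcal Q=\|\Theta\|_{\ell^2(\Omega)}$ is at most $1$. Let $\mathsf A_i=\phi z_i^2$. By (C.2)–(C.4),
$$\mathsf A_i^{n+1}-\mathsf A_i^n+\Delta\mathsf F_i=\mathsf s_i,\qquad\sum_{n,j}|\mathsf s_i|\lesssim\mathsf M:=\sigma^8+\sigma^{20}\mathcal Q,$$
where $\mathsf F_i=\phi\big(\lambda_iz_i^2+O(|z_i|^3+|z_i|\Theta+\Theta^2)\big)$. Since $\mathsf A_i\ge0$ has compact support, $\sum_j\mathsf A_i^n\lesssim\mathsf M$ for every $n$.

For $i\ne l$, consider the interaction functional $\sum_{j'\le j}\mathsf A_i^n(j')\mathsf A_l^n(j)$. Its increments in time sum to zero. Summation by parts gives
$$\Big|\sum_{n,j}\big(\mathsf A_i^n(j+1)\mathsf F_l^n(j)-\mathsf A_l^{n+1}(j)\mathsf F_i^n(j)\big)\Big|\lesssim\mathsf M^2.$$
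On $\Omega\setminus\Omega_0$ the summand is $(\lambda_l-\lambda_i)z_i^2z_l^2+O(\sigma^5\Theta^2)$, because $|z|+\Theta\lesssim\sigma^5$. The set $\Omega_0$ contributes $O(\sigma^8)$. Hence
$$\sum_\Omega z_i^2z_l^2\lesssim\mathsf M^2+\sigma^8+\sigma^5\mathcal Q^2.$$

Next, $\mathsf A=\sum_i\mathsf A_i$ satisfies
$$\max_j\mathsf A^n\le\sum_j|\Delta\mathsf A^n|\lesssim(\mathsf M\Gamma_n)^{1/2}+\Gamma_n+\sum_{j:(n,j)\in\Omega_0}|z|^2.$$
Thus $\sum\mathsf A^3\lesssim\mathsf M(\mathsf M\sigma^{40}+\sigma^{16})\lesssim\mathsf M^2$, and so $\sum_\Omega|z|^6\lesssim\mathsf M^2+\sigma^8$. Combining these bounds gives $\mathcal Q^2\lesssim\sigma^8+\sigma^5\mathcal Q^2$. Therefore $\mathcal Q\le1$.

**Step 3: closing the induction.** Multiply (C.4) by $\phi_j^{n+1}$ and sum by parts. The source contributes $O(\sigma^{20})$. By (C.1) and (C.3), so do the cells with $|y|\le C$. On the rest of $\Omega_0$,
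$$\phi_j^n-\sum_kp_k^i\phi^{n+1}_{j+k}=(\lambda_i-\kappa)\,\sigma^2\chi'(\sigma^2(Y_n-y))+O(\sigma^4).$$
There we also have $|\nabla\phi|\lesssim\sigma^2$ and $|\mathfrak f_i|\lesssim\sigma^5|z|^2+|z|\Theta_0+\Theta_0^2$. Since $|\lambda_i-\kappa|\gtrsim\sigma$ for each $i$, (C.2) yields
$$\sigma\sum_n\sum_{y\ge0}\sigma^2\chi'(\sigma^2(Y_n-y))\,|z|^2\lesssim\sigma^4\sum_{\Omega_0}|z|^2+\sigma^{20}\lesssim\sigma^2\mathcal Z(Y)+\sigma^{20}.$$
By (C.1), the left side is at least $c\sigma\mathcal Z(Y)-C\sigma^{39}$. Hence $\mathcal Z(Y)\lesssim\sigma^{19}$, which is below $\sigma^{10}$ for small $\sigma$. ∎
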